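\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Tamed Euler schemes and KPZ universality]{Tamed Euler schemes and weak universality of the KPZ equation for measurable nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an explicit lattice model of weakly asymmetric interface growth converges to the KPZ equation for every even Borel nonlinearity of polynomial growth whose second Hermite coefficient is not zero. Neither regularity of the nonlinearity nor an invariant measure is used. If the nonlinearity is tamed, the convergence holds uniformly on bounded time intervals, in all moments and at an algebraic rate.
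\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the large scale behaviour of the recursion
\begin{equation}\label{eq:model}
\begin{split}
h(t+1,x)={}&\tfrac12\big[h(t,x+\tfrac12)+h(t,x-\tfrac12)\big]\\
&+\delta F\big(h(t,x+\tfrac12)-h(t,x-\tfrac12)\big)+\xi(t+1,x),
\end{split}
\end{equation}
where $F$ is even, $\delta$ is small and the $\xi(t,x)$ are independent standard Gaussian variables. It describes an interface whose speed depends weakly on its slope. For $F(u)=u^2$ it is also an explicit Euler scheme for the Kardar--Parisi--Zhang (KPZ) equation. The weak universality conjecture predicts that the scaling limit is the KPZ equation whatever $F$ may be, and that $F$ enters the limit through one constant only.

For continuum models with the same scaling, Hairer and Quastel~\cite{HQ} proved this when $F$ is a polynomial. Hairer and Xu~\cite{HX} treated functions with more than seven derivatives, and Kong and Zhao~\cite{KZ} lowered the requirement to a H\"older continuous second derivative; see also Kong, Wang and Xu~\cite{KWX}. These proofs expand $F$ to second order around the solution of the linear equation. They therefore leave open even the case $F(u)=|u|$, although the limiting constant is a Gaussian integral which makes sense for measurable $F$. Gubinelli and Perkowski~\cite{GP} and Yang~\cite{Yang} need less smoothness, but they work with models that have an explicit Gaussian invariant measure. No explicit invariant measure is known for~\eqref{eq:model} with general $F$.

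In discrete time, Cannizzaro and Matetski~\cite{CM} analysed a scheme with quadratic nonlinearity. The closest result to ours is due to Adhikari and Chatterjee~\cite{AC}. They consider the two-point recursion above with a smooth nonlinearity and weak noise, so that only a Taylor polynomial at the origin matters. In~\eqref{eq:model} the slopes are of order one and all of $F$ contributes.

We prove universality for~\eqref{eq:model} with no regularity assumption on $F$. To our knowledge it was not previously known for $F(u)=|u|$, let alone for discontinuous $F$. For convergence in all moments we use the taming method of Hutzenthaler, Jentzen and Kloeden~\cite{HJK2} and Sabanis~\cite{Sab}, in the form given to it for stochastic evolution equations by Gy\"ongy, Sabanis and \v{S}i\v{s}ka~\cite{GSS}. There the nonlinear term of an explicit scheme is made bounded, estimates are derived from that bound, and the same estimates show that the modification disappears in the limit. L\^e and Ling~\cite{LL} have applied taming to irregular drifts in finite dimensions, and Dasgupta, Das Sarma and Kim~\cite{DDK} used saturated nonlinearities to stabilise simulations of growth. In our proof a cut-off at large slopes takes the place of smoothness: a bounded function becomes smooth once it is averaged over one step of the noise.

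We use a Cole--Hopf transform, as Bertini and Giacomin~\cite{BG} did. As in Dembo and Tsai~\cite{DT}, it linearises the dynamics only up to an error. Showing that this error averages out is a form of the second order Boltzmann--Gibbs principle of Gon\c{c}alves and Jara~\cite{GJ}. The main new step, Theorem~\ref{thm:apriori}, replaces the invariant measure in that principle by a bound on the response of the error to a change of the initial slopes.

The scheme and the results are stated in Section~\ref{sec:main}. Section~\ref{sec:apriori} contains the estimates on short time intervals. In Section~\ref{sec:conv} they are combined with a stopping argument to prove convergence. Section~\ref{sec:ex} discusses particular nonlinearities and shows that moments can diverge without taming.

\section{Main results}\label{sec:main}

Fix $T>0$, write $\T=\R/\Z$ and let $W$ be a space-time white noise on $[0,\infty)\times\T$. The letter $\zeta$ denotes a standard Gaussian variable.

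\begin{assumption}\label{ass:F}
The function $F:\R\to\R$ is even, Borel measurable and of at most polynomial growth, and
\[
\beta:=\E\big[F(2\zeta)(\zeta^2-1)\big]\neq0 .
\]
\end{assumption}

\begin{assumption}\label{ass:H}
The initial condition $H_0:\T\to\R$ is deterministic and Lipschitz continuous.
\end{assumption}

The limit will be the KPZ equation
\begin{equation}\label{eq:kpz}
\partial_tH=\tfrac18\partial_x^2H+\tfrac\beta8(\partial_xH)^2+W,\qquad H(0)=H_0 .
\end{equation}

\begin{definition}[Solution]
The solution of~\eqref{eq:kpz} is $H:=\beta^{-1}\log\Y$, where $\Y$ is the mild It\^o solution of
\begin{equation}\label{eq:she}
\partial_t\Y=\tfrac18\partial_x^2\Y+\beta\Y W,\qquad \Y(0)=e^{\beta H_0}.
\end{equation}
\end{definition}

We use the following classical facts; see Walsh~\cite{Walsh} and Mueller~\cite{Mu}. The field $\Y$ is continuous and strictly positive, it depends monotonically on its initial condition, and its supremum over $[0,T]\times\T$ has all moments. As a function with values in $L^q(\Omega)$, $q<\infty$, it is H\"older continuous with exponents $1/4$ in time and $1/2$ in space.

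We turn to the discretization. For $N\in\mathbb N$ let
\[
\delta:=N^{-1/2},\qquad n:=\lfloor TN^2\rfloor,\qquad \Lambda_t:=(\Z+t/2)/N\Z,\quad t=0,1,\dots
\]
The operators
\[
P\eta(x):=\tfrac12\big[\eta(x+\tfrac12)+\eta(x-\tfrac12)\big],\qquad
\nabla\eta(x):=\eta(x+\tfrac12)-\eta(x-\tfrac12)
\]
map functions on either of the two lattices to functions on the other. For $x\in\Lambda_{t+1}$ set
\[
\mathcal C(t,x):=\Big[\frac t{N^2},\frac{t+1}{N^2}\Big)\times\Big[\frac{x-1/2}N,\frac{x+1/2}N\Big),\qquad
\xi(t+1,x):=N^{3/2}W(\mathcal C(t,x)).
\]
These variables are independent and standard Gaussian. Let $\F_t$ be generated by $\xi(1),\dots,\xi(t)$. The tamed scheme starts from $h^N(0,x)=\delta^{-1}H_0(x/N)$ and is given by
\begin{equation}\label{eq:scheme}
h^N(t+1)=Ph^N(t)+\delta F_N(\nabla h^N(t))+\xi(t+1),\qquad F_N:=\frac{F}{1+\delta|F|}.
\end{equation}
The tamed nonlinearity is even and satisfies
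\begin{equation}\label{eq:tame}
\delta|F_N|\le1,\qquad |F_N|\le|F|,\qquad |F_N-F|\le\delta F^2 .
\end{equation}

Put $\kappa:=1/2400$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:F} and~\ref{ass:H} there are real numbers $c_N$ with the following property. For every $q\in[1,\infty)$ there is a constant $c$ such that, for all $N$,
\[
\E\max_{0\le t\le n}\,\max_{x\in\Lambda_t}\big|\delta h^N(t,x)-c_Nt-H(t/N^2,x/N)\big|^q\le cN^{-\kappa q}.
\]
\end{theorem}

For the original model we obtain the same rate outside an event of very small probability.

\begin{theorem}[Universality]\label{thm:univ}
Let Assumptions~\ref{ass:F} and~\ref{ass:H} hold and let $\tilde h^N$ solve~\eqref{eq:model} with $\tilde h^N(0)=h^N(0)$. There are real numbers $\tilde c_N$ and a constant $c$ such that, for every $M>0$,
\[
\sup_N N^M\,\P\Big(\max_{0\le t\le n}\,\max_{x\in\Lambda_t}\big|\delta\tilde h^N(t,x)-\tilde c_Nt-H(t/N^2,x/N)\big|>cN^{-\kappa}\Big)<\infty .
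\]
In particular the maximum tends to zero almost surely.
\end{theorem}

The exponent $\kappa$ has not been optimised. The proofs use that the noise is Gaussian and independent in time. They do not cover the continuum models of~\cite{HQ,HX}, whose noise is smooth in time.

\section{A priori estimates}\label{sec:apriori}

From now on $N$ is large and $L:=\log N$. Constants $c$ and $C$ do not depend on $N$. To prove Theorem~\ref{thm:main} we put $G(u):=F_N(u)\one_{|u|\le L}$, and to prove Theorem~\ref{thm:univ} we put $G(u):=F(u)\one_{|u|\le L}$. In both cases $G$ is even and $|G|\le L^C$. We study
\begin{equation}\label{eq:h}
h(t+1)=Ph(t)+\delta G_t+\xi(t+1),\qquad G_t:=G(\nabla h(t)),
\end{equation}
and show at the end that the cut-off is very unlikely to be reached. Let
\[
\beta_N:=\E[G(2\zeta)(\zeta^2-1)],\qquad b:=\beta_N\delta .
\]
By~\eqref{eq:tame} and the Gaussian tail bound, $|\beta_N-\beta|\le c\delta$.

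An event has \emph{overwhelming probability} if its complement has probability at most $c_MN^{-M}$ for every $M$. We write $X\les a$, or $X=O(a)$, if there is $C$ such that $|X|\le L^Ca$ with overwhelming probability. These statements are uniform in times, sites and all other parameters, so polynomially many of them hold simultaneously. If $a\ge N^{-c}$ is deterministic and $\E X^2\le N^c$, then $X\les a$ implies the same bound for every conditional expectation of $X$. Wherever we need such a second moment bound, it holds because $G$ is bounded and the noise is Gaussian.

The maximum norm on the lattice is $\|\cdot\|$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the $\ell^1$ and $\ell^2$ norms. The kernel $p_r$ of $P^r$ is a periodised binomial distribution. For $i\in\{0,1\}$ and $0\le r\le2n$ it satisfies the standard bounds
\begin{equation}\label{eq:kernel}
\begin{gathered}
\|\nabla^ip_r\|_1\le c(1+r)^{-i/2},\qquad \|\nabla^ip_r\|\le c(1+r)^{-(i+1)/2},\\
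\sum_x|x|\,|\nabla^ip_r(x)|\le c(1+r)^{(1-i)/2},
\end{gathered}
\end{equation}
where $|x|$ is the periodic distance to the origin. Let $Z(t):=\sum_{s=1}^tP^{t-s}\xi(s)$. Since $\|\nabla\eta\|_2^2+4\|P\eta\|_2^2=4\|\eta\|_2^2$, we have
\begin{equation}\label{eq:var}
\operatorname{Var}\sum_x\eta(x)\nabla Z(t,x)=\sum_{r<t}\|\nabla P^r\eta\|_2^2=4\|\eta\|_2^2-4\|P^t\eta\|_2^2 .
\end{equation}
Hence, with overwhelming probability,
\begin{equation}\label{eq:Z}
\|\nabla P^rZ(t)\|\le\tfrac12L(1+r)^{-1/4},\qquad 0\le r,t\le2n .
\end{equation}

\begin{lemma}\label{lem:mart}
Let $(D_i)$ be a sequence of at most $N^c$ martingale differences with $D_i\les1$ and $\E D_i^2\le N^c$. Then $\sum a_iD_i\les(\sum a_i^2)^{1/2}$ for deterministic $a_i$.
\end{lemma}

\begin{proof}
For a suitable $C$, all the $D_i$ agree with $D_i\one_{|D_i|\le L^C}$ with overwhelming probability. The conditional means of the truncated variables are smaller in $L^1(\Omega)$ than any power of $N^{-1}$. Subtract them and apply Azuma's inequality.
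\end{proof}

Let $R$ be the power of two with $\delta^{-3/2}\le R<2\delta^{-3/2}$. Denote by $\G_C$ the set of functions $\eta$, on either lattice, such that
\[
\|\nabla P^r\eta\|\le L^C(1+r)^{-1/4}\quad\text{for }0\le r\le R .
\]
In this section $h$ is the solution of~\eqref{eq:h} started from some $\eta\in\G_C$, with $C$ arbitrary but fixed.

For $s\ge1$ the field $k(s):=h(s)-\xi(s)$ is $\F_{s-1}$-measurable. The function $G^*(u):=\E G(u+\sqrt2\zeta)$ has Lipschitz constant $O(1)$, and
\begin{equation}\label{eq:split}
G_s=G^*(\nabla k(s))+\m_s .
\end{equation}
Given $\F_{s-1}$, the variables $\m_s(y)$ are centred, and those at pairwise non-adjacent sites are independent. Dividing the sites into three classes, we get from Lemma~\ref{lem:mart} that for deterministic $K$
\begin{equation}\label{eq:m}
\sum_{s\ge1}\sum_yK(s,y)\m_s(y)\les\Big(\sum_{s,y}K(s,y)^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:short}
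For $0\le r,s\le R$,
\begin{align}
\|\nabla P^rh(s)\|&\les(1+r)^{-1/4},\label{eq:s1}\\
\|\nabla P^rG_s\|&\les(1+r)^{-3/4}+(1+r)^{-1/2}(1+s)^{-1/4}.\label{eq:s2}
\end{align}
If $\bar h$ is the solution started from $\bar\eta\in\G_C$ and driven by the same noise, then
\begin{equation}\label{eq:s3}
\|\nabla(h-\bar h)(s)\|\les\varepsilon,\qquad\text{where }\ \varepsilon:=\delta+\|\nabla(\eta-\bar\eta)\| .
\end{equation}
\end{lemma}

\begin{proof}
Write $h(s)=P^s\eta+Z(s)+v(s)$ with $v(s)=\delta\sum_{j<s}P^{s-1-j}G_j$, and let $a:=\max_{s\le R}\|\nabla v(s)\|$. For $s\ge1$, \eqref{eq:split} gives
\[
G_s=G^*(\nabla PZ(s-1))+\m_s+O(s^{-1/4}+a).
\]
The mean of the first term does not depend on the site, and the covariance matrix of $\nabla PZ(s-1)$ is at most $4I$ by~\eqref{eq:var}. Gaussian concentration shows that $\nabla P^r$ applied to this term is $O(\|\nabla p_r\|_2)$. By~\eqref{eq:m} the same holds for $\m_s$. Thus
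\[
\|\nabla P^rG_s\|\les(1+r)^{-3/4}+(1+r)^{-1/2}\big((1+s)^{-1/4}+a\big),
\]
which is also true for $s=0$. Summation yields $a\les\delta R^{1/4}+\delta R^{1/2}a$. As $\delta R^{1/2}\le2\delta^{1/4}$, it follows that $a\les\delta R^{1/4}\le R^{-1/4}$. This proves~\eqref{eq:s2} and, with~\eqref{eq:Z}, also~\eqref{eq:s1}.

The difference $J:=h-\bar h$ satisfies
\[
\nabla J(s)=\nabla P^sJ(0)+\delta\sum_{j<s}\nabla P^{s-1-j}(G_j-\bar G_j).
\]
The term $j=0$ is $O(\delta)$. For $j\ge1$ we have $k(j)-\bar k(j)=J(j)$, so that
\begin{equation}\label{eq:Gdiff}
G_j-\bar G_j=O(\|\nabla J(j)\|)+\m_j-\bar\m_j .
\end{equation}
The martingale terms contribute $O(\delta)$, by~\eqref{eq:m} and~\eqref{eq:var}. Therefore $\max_s\|\nabla J(s)\|\les\varepsilon+\delta R^{1/2}\max_s\|\nabla J(s)\|$, which gives~\eqref{eq:s3}.
\end{proof}

Next we introduce the Cole--Hopf transform. For a number $\mu$, to be fixed shortly, let
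\[
\gamma:=\tfrac12b^2+\delta^2\mu,\qquad Y(t):=e^{bh(t)-\gamma t},\qquad \theta:=\delta^{-1}\big(e^{b\xi-b^2/2}-1\big).
\]
Since $PY=e^{P\log Y}\cosh(b\nabla h/2)$, equation~\eqref{eq:h} is equivalent to
\begin{equation}\label{eq:CH}
Y(t+1)=\big(1+\delta\theta(t+1)\big)\big(PY(t)+\delta^2f(t)\big),
\end{equation}
where
\[
f(t):=e^{P\log Y(t)}\,w(\nabla h(t)),\qquad w(u):=\delta^{-2}\big[e^{\delta^2(\beta_NG(u)-\mu)}-\cosh(bu/2)\big].
\]
Without $f$ this is a linear scheme for~\eqref{eq:she}. There are about $\delta^{-4}$ steps, so we must show that averages of $f$ are much smaller than $\delta^2$.

Let $w_0(u):=\beta_NG(u)-\beta_N^2u^2/8-\mu_0$, with $\mu_0$ determined by $\E w_0(2\zeta)=0$. If $\mu=O(1)$, then
\begin{equation}\label{eq:w}
w=w_0+\mu_0-\mu+\delta^2\tilde w,\qquad |\tilde w(u)|\le L^C(1+u^4)e^{|bu|}.
\end{equation}
For $r\ge1$ put $\sigma_r^2:=4-4\|p_r\|_2^2\in[2,4]$ and $w_r(\rho):=\E w_0(\rho+\sigma_r\zeta)$. The function $\Phi(\rho,a):=\E w_0(\rho+\sqrt a\zeta)$ is even in $\rho$ and satisfies $\partial_a\Phi=\frac12\partial_\rho^2\Phi$. Moreover $\partial_\rho^4\Phi=O(1)$ for $a\in[2,4]$. The definitions of $\mu_0$ and $\beta_N$ give $\Phi(0,4)=\partial_\rho^2\Phi(0,4)=0$. As $4-\sigma_r^2\le cr^{-1/2}$, Taylor's formula shows that for $1\le r\le R$ and $\rho\les r^{-1/4}$
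\begin{equation}\label{eq:wr}
w_r(\rho)\les r^{-1},\qquad w_r'(\rho)\les r^{-3/4},\qquad w_r''(\rho)\les r^{-1/2}.
\end{equation}

Conditional expectations of $f$ will be expressed through
\[
A_\ell[\varphi](\eta):=\E\Big[e^{b(Ph(\ell)-P^{\ell+1}\eta)(0)}\varphi\big(\nabla h(\ell,0)\big)\Big],\qquad 0\le\ell\le R,
\]
where $\eta$ is a function on $\Lambda_{\ell+1}$. For $0\le s\le\ell$ and $r:=\ell-s$ define
\[
\omega_s:=\exp\Big(b\big(P^{r+1}h(s)-P^{\ell+1}\eta\big)(0)+\frac{b^2}2\sum_{j=1}^r\|p_j\|_2^2\Big).
\]
Here
\begin{equation}\label{eq:omega}
P^{r+1}h(s)-P^{\ell+1}\eta=P^{r+1}Z(s)+\delta\sum_{j<s}P^{\ell-j}G_j,
\end{equation}
and so $\omega_s-1\les\delta R^{1/4}+\delta^2R\les\delta^{1/2}$. For $r\ge1$ let
\[
g_r(\eta):=\delta^{-1}\Big[e^{b\delta P^rG(\nabla\eta)}\,w_r\big(\nabla P^r\eta+\delta\nabla P^{r-1}G(\nabla\eta)\big)-w_r(\nabla P^r\eta)\Big](0).
\]
This function depends only on the increments of $\eta$ over the $r+2$ sites nearest to the origin. It is invariant under the reflection $\eta\mapsto\eta(-\,\cdot)$, because $G$ and $w_r$ are even. By~\eqref{eq:kernel}, \eqref{eq:s1} and~\eqref{eq:wr},
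\begin{equation}\label{eq:g}
g_r(h(s))\les r^{-5/4}+\delta r^{-1}\les r^{-5/4}.
\end{equation}

\begin{lemma}\label{lem:duhamel}
For $\ell\le R$ and $\eta\in\G_C$,
\begin{equation}\label{eq:duhamel}
A_\ell[w_0](\eta)=\omega_0\,w_\ell\big(\nabla P^\ell\eta(0)\big)+\delta\sum_{s<\ell}\E\big[\omega_sg_{\ell-s}(h(s))\big]\les(1+\ell)^{-1}+\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_s:=\omega_sw_r(\nabla P^rh(s,0))$, so that $\E X_\ell=A_\ell[w_0](\eta)$. The noise $\xi=\xi(s+1)$ enters $X_{s+1}$ through $P^r\xi(0)$ and $\nabla P^{r-1}\xi(0)$. These variables are independent, since one kernel is even and the other is odd. Their variances are $\|p_r\|_2^2$ and $\sigma_r^2-\sigma_{r-1}^2$, where $\sigma_0=0$. Integrating them out gives $\E[X_{s+1}|\F_s]=X_s+\delta\omega_sg_r(h(s))$. Sum over $s$ and use~\eqref{eq:wr} and~\eqref{eq:g}.
\end{proof}

We now fix $\mu$. Write $\Psi:=A_R[w]$ and require that
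\begin{equation}\label{eq:mu}
\E\big[\Psi(Z(n,y+\cdot))\one_{Z(n)\in\G_1}\big]=0,\qquad y\in\Lambda_{n+1}.
\end{equation}
The left-hand side has the form $\delta^{-2}(a_1e^{-\delta^2\mu}-a_2)$, where $a_1,a_2\to1$ do not depend on $\mu$ or $y$. At $\mu=\mu_0$ it is $O(\delta)$, by~\eqref{eq:w} and~\eqref{eq:duhamel}. Hence~\eqref{eq:mu} has a unique solution, and $\mu-\mu_0\les\delta$. It follows that $\gamma\les\delta^2$ and
\begin{equation}\label{eq:A}
A_\ell[w](\eta)\les(1+\ell)^{-1}+\delta,\qquad \ell\le R,\ \eta\in\G_C .
\end{equation}

The next lemma says that a symmetric observable has no linear response to a constant slope.

\begin{lemma}\label{lem:sym}
Let $g$ be a Borel function, with $|g|\le1$, of the increments of $\eta$ over $m\le N/2$ consecutive sites placed symmetrically about the origin. For $t\ge1$ put $\Gamma(\eta):=\E g(\eta+Z(t))$, with $Z(t)$ taken on the lattice of $\eta$. Then
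\[
|\Gamma(\eta)-\Gamma(\bar\eta)|\le cm^{3/2}\|\nabla(\eta-\bar\eta)\| .
\]
If in addition $g$ is reflection invariant and $\|\nabla\eta\|,\|\nabla\bar\eta\|\le a$, then
\[
|\Gamma(\eta)-\Gamma(\bar\eta)|\le cm^3\big(a\|\nabla(\eta-\bar\eta)\|+\|\nabla^2(\eta-\bar\eta)\|\big).
\]
\end{lemma}

\begin{proof}
The field $Z(t)$ is the sum of $\xi(t)$ and an independent field. Hence the first two derivatives of $\Gamma$ on Euclidean $\R^m$ are bounded by an absolute constant. After subtracting a constant, any $\psi$ has Euclidean norm at most $m^{3/2}\|\nabla\psi\|$ on the $m$ sites. This proves the first claim.

Let $l(x)=\lambda x$, where $\lambda$ is one of the increments of $\eta-\bar\eta$ on these sites. Replacing $\eta$ by $\bar\eta+l$ changes $\Gamma$ by at most $cm^{5/2}\|\nabla^2(\eta-\bar\eta)\|$. Reflection invariance gives $\Gamma(l/2)=\Gamma(-l/2)$. So $\Gamma(\bar\eta+l)-\Gamma(\bar\eta)$ equals the second difference of $\Gamma$ at $-l/2$ in the directions $l$ and $\bar\eta+l/2$. Its modulus is at most $cm^3|\lambda|a$.
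\end{proof}

\begin{theorem}[A priori estimate]\label{thm:apriori}
For $\eta,\bar\eta\in\G_1$,
\[
\Psi(\eta)-\Psi(\bar\eta)\les\delta^{1+10\kappa}\big(\delta+\|\nabla(\eta-\bar\eta)\|\big).
\]
\end{theorem}

\begin{proof}
Take $\ell=R$ and let $\bar h$ and $\varepsilon$ be as in Lemma~\ref{lem:short}. For a quantity $X$ built from $h$, let $\bar X$ be its counterpart for $\bar h$ and put $\Delta X:=X-\bar X$. From~\eqref{eq:omega}, \eqref{eq:Gdiff}, \eqref{eq:s3} and~\eqref{eq:m} we get
\begin{equation}\label{eq:Domega}
\Delta\omega_s\les\delta^2(1+R\varepsilon+R^{1/4})\les\delta^{1/2}\varepsilon .
\end{equation}
By~\eqref{eq:w},
\[
\Psi=A_R[w_0]+(\mu_0-\mu)\E\omega_R+\delta^2\E[\omega_R\tilde w(\nabla h(R,0))].
\]
The second term contributes $O(\delta^{3/2}\varepsilon)$ to $\Delta\Psi$. In the third we replace $\omega_R$ by $1$, at the cost $O(\delta^{5/2})$. Averaging over $\xi(R)$ then turns $\tilde w$ into a function of $\nabla k(R,0)$ whose derivative is $O(1)$ at arguments of size $O(1)$. So this term also contributes $O(\delta^{3/2}\varepsilon)$.

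In~\eqref{eq:duhamel}, the first term contributes $O(R^{-3/4}\varepsilon)=O(\delta^{9/8}\varepsilon)$. The term $s=0$ contributes $O(\delta R^{-5/4})$, which is smaller. As $10\kappa=1/240$, it remains to prove that
\begin{equation}\label{eq:goal}
\sum_{s=1}^{R-1}\big|\E\Delta[\omega_sg_r(h(s))]\big|\les\delta^{1/240}\varepsilon,\qquad r=R-s .
\end{equation}
We split the sum at $r_1:=\lceil\delta^{-1/60}\rceil$. The variable
\[
\omega_s^-:=\omega_s\exp\big(-bP^{r+1}\xi(s,0)\big)
\]
is $\F_{s-1}$-measurable, equals $\omega_s+O(\delta)$ and also satisfies~\eqref{eq:Domega}.

\emph{Terms with $r>r_1$.} Let $\rho:=\nabla P^rh(s,0)$ and $d:=\nabla P^{r-1}G_s(0)$. Then $\rho\les r^{-1/4}$, $d\les r^{-1/2}$ and $\Delta\rho\les\varepsilon$. By Taylor's formula and~\eqref{eq:wr},
\[
\omega_sg_r(h(s))=\omega_s^-w_r'(\rho)\,d+b\,\omega_s^-w_r(\rho)P^rG_s(0)+O(\delta r^{-5/4}).
\]
By~\eqref{eq:Gdiff} and~\eqref{eq:m}, $\Delta P^rG_s(0)\les\varepsilon+r^{-1/4}$. The difference of the second term is therefore
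\[
O\big(\delta\varepsilon r^{-3/4}+\delta r^{-5/4}\big)=O(\varepsilon r^{-5/4}),
\]
because $\delta\le\varepsilon$ and $\delta\le r^{-1/2}$. For the first term, \eqref{eq:Domega}, \eqref{eq:wr} and~\eqref{eq:s2} give
\[
\Delta[\omega_s^-w_r'(\rho)d]=\bar\omega_s^-w_r'(\bar\rho)\,\Delta d+O\big(\varepsilon r^{-5/4}+\varepsilon r^{-1}s^{-1/4}\big).
\]
We have no useful pathwise bound on $\Delta d$, so we condition on $\F_{s-1}$. For a site $y$ let $z:=\nabla\xi(s,y)$ and
\[
a_y(u):=\E\big[w_r'(\bar\rho)G(u+z)\,\big|\,\F_{s-1}\big].
\]
Conditionally, $\bar\rho$ is the sum of $\lambda z$ and a Gaussian variable independent of $z$, where $|\lambda|\le\|\nabla p_r\|_2\le cr^{-3/4}$. Taking $u+z$ as the variable of integration, we find that
\[
a_y'(u)=\E\Big[\big(\tfrac12z\,w_r'(\bar\rho)-\lambda w_r''(\bar\rho)\big)G(u+z)\,\Big|\,\F_{s-1}\Big]\les r^{-3/4},
\]
uniformly in $u$. Hence, by~\eqref{eq:s3},
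\[
\E[w_r'(\bar\rho)\Delta d\,|\,\F_{s-1}]=\sum_y\nabla p_{r-1}(-y)\big[a_y(\nabla k(s,y))-a_y(\nabla\bar k(s,y))\big]\les\varepsilon r^{-5/4}.
\]
The terms of~\eqref{eq:goal} with $r>r_1$ thus add up to $O(\varepsilon r_1^{-1/4}+\varepsilon R^{-1/4})=O(\delta^{1/240}\varepsilon)$.

\emph{Terms with $r\le r_1$.} Let $S:=\lceil\delta^{-1/3}\rceil$ and $u:=s-S\ge1$. By~\eqref{eq:g} we may replace $g_r$ by its truncation $g$ at the levels $\pm L^C$, for a large $C$. This preserves locality and reflection invariance.

Fix any value $\psi$ of $h(u)$. At most $2S^2$ later space-time points influence $g(h(s))$. At each of them the conditional law of $h$ is Gaussian with variance one, and the nonlinearity shifts its mean by $O(\delta)$. By the chain rule for relative entropy and Pinsker's inequality, the law of $h$ on these points is within $O(\delta S)$ in total variation of the law for $G=0$. Also $\omega_s/\omega_u=1+O(\delta S^{1/4})$. Consequently
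\[
\E\big[(\omega_s/\omega_u)\,g(h(s))\,\big|\,h(u)=\psi\big]=\E g\big(P^S\psi+Z(S)\big)+D(\psi),
\]
where $\sup|D|\les\delta S$, and $D$ depends on the increments of $\psi$ over at most $2S$ sites.

Now integrate over $\xi(u)$. The factor $\omega_u/\omega_u^-$ shifts this noise by $bp_{r+S+1}$ and produces a deterministic constant $c_r\in[1,2]$. Put
\[
k_*:=k(u)+bp_{r+S+1},\quad \Gamma(\psi):=\E g(\psi+Z(S+1)),\quad D_*(\psi):=\E D(\psi+Z(1)).
\]
Then
\[
\E[\omega_sg(h(s))\,|\,\F_{u-1}]=c_r\,\omega_u^-\big(\Gamma(P^Sk_*)+D_*(k_*)\big).
\]
Lemma~\ref{lem:short} and~\eqref{eq:kernel} give $\|\nabla P^Sk_*\|\les S^{-1/4}$, and likewise for $\bar k_*$. They also give $\|\nabla\Delta k_*\|\les\varepsilon$ and $\|\nabla^2P^S\Delta k_*\|\les S^{-1/2}\varepsilon$. We apply the second part of Lemma~\ref{lem:sym} to $\Gamma$ and the first part to $D_*$. This yields
\[
\E\Delta[\omega_sg(h(s))]\les\big(\delta^{1/2}+r_1^3S^{-1/4}+\delta S^{5/2}\big)\varepsilon\les\delta^{1/30}\varepsilon .
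\]
There are $r_1$ such terms, so their sum is $O(\delta^{1/60}\varepsilon)$. This proves~\eqref{eq:goal}.
\end{proof}

\section{Convergence}\label{sec:conv}

In this section $h$ solves~\eqref{eq:h} with $h(0)=h^N(0)$. Let $\tau$ be the first time $t$ at which one of the following conditions fails:
\begin{align}
&\delta^\kappa\le Y(t,x)\le\delta^{-\kappa}\quad\text{for all }x,\label{eq:B1}\\
&|Y(t,x)-Y(s,y)|\le\delta^{1-2\kappa}\big((t-s)^{1/4}+|x-y|^{1/2}\big)\quad\text{for all }s\le t,\ x,\ y,\label{eq:B2}\\
&\|\nabla h(t)-\nabla Z(t)\|\le\delta^{1-4\kappa}\quad\text{and}\quad h(t)\in\G_1 .\label{eq:B3}
\end{align}
This is a stopping time, and $\tau\ge1$ by Assumption~\ref{ass:H}. We first show that $f$ averages out before $\tau$.

\begin{lemma}\label{lem:avg}
Let $1\le m,t\le n$. Let $K(s,y)$, $y\in\Lambda_{s+1}$, be deterministic and vanish except for at most $m$ values of $s\in[0,t)$. If $\|K(s)\|_1\le c$ and $\|K(s)\|\le cm^{-1/2}$, then
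\[
\one_{\tau\ge t}\sum_{s,y}K(s,y)f(s,y)\les\delta^{-\kappa}m^{1/4}+\delta^{5\kappa}m^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\ell$ range over $0,1,2,4,8,\dots$ and let $\ell'$ be the successor of $\ell$ in this list.

\emph{Lags up to $R$.} For $\ell\le R$ define
\[
f_\ell(s,y):=\E\big[\one_{\tau>(s-R)^+}f(s,y)\,\big|\,\F_{(s-\ell)^+}\big].
\]
Then $f_0=f$ for $s<\tau$. With $j:=\ell\wedge s$, the Markov property gives
\begin{equation}\label{eq:fl}
f_\ell(s,y)=\one_{\tau>(s-R)^+}\,e^{-\gamma j+P^{j+1}\log Y(s-j,y)}A_j[w]\big(h(s-j,y+\cdot)\big).
\end{equation}
Restart the scheme at time $(s-R)^+<\tau$, when~\eqref{eq:B1} and~\eqref{eq:B3} hold. By~\eqref{eq:omega} the exponential in~\eqref{eq:fl} is $O(\delta^{-\kappa})$. By~\eqref{eq:s1} there is $C$ such that $h(s-j)\in\G_C$ with overwhelming probability. So~\eqref{eq:A} yields
\begin{equation}\label{eq:flb}
f_\ell(s,y)\les\delta^{-\kappa}\big((1+\ell\wedge s)^{-1}+\delta\big).
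\end{equation}

For $\ell<R$ the difference $f_\ell-f_{\ell'}$ vanishes if $s\le\ell$. Otherwise it is $O(a_\ell)$ with $a_\ell:=\delta^{-\kappa}(1/\ell'+\delta)$. Given $\F_{(s-\ell')^+}$ it is centred, and its values at sites with mutual distances above $2\ell'$ are independent.

If $\ell\le\delta^{-1}$, divide the pairs $(s,y)$ into at most $c\ell'^2$ classes. In each class $s$ is fixed modulo $\ell'$, and sites with equal $s$ are more than $2\ell'$ apart. Lemma~\ref{lem:mart} applies within each class. By the Cauchy--Schwarz inequality,
\[
\sum K(f_\ell-f_{\ell'})\les\ell'a_\ell\Big(\sum K^2\Big)^{1/2}\les\delta^{-\kappa}m^{1/4}.
\]
If $\delta^{-1}<\ell<R$, sum over $y$ first and divide only according to $s$ modulo $\ell'$. The bound is then
\[
(\ell'm)^{1/2}a_\ell\les\delta^{1/4-\kappa}m^{1/2}.
\]
By~\eqref{eq:flb}, the part of $\sum Kf_R$ with $s<R$ is $O(\delta^{-\kappa}+\delta^{1/4-\kappa}m^{1/2})$. All these bounds are sufficient.

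\emph{Lags beyond $R$.} Let $u:=s-R\ge0$. For $u<\tau$,
\[
f_R(s,y)=V(u,y)\Psi(h(u,y+\cdot)),\qquad V(u,y):=e^{-\gamma R+P^{R+1}\log Y(u,y)} .
\]
Theorem~\ref{thm:apriori} provides $\chi=L^C\delta^{1+10\kappa}$ such that $|\Psi(\eta)-\Psi(\bar\eta)|\le\chi(\delta+\|\nabla(\eta-\bar\eta)\|)$ on $\G_1$. The function
\[
\hat\Psi(\eta):=\inf_{\bar\eta\in\G_1}\big\{\Psi(\bar\eta)+\chi\|\nabla(\eta-\bar\eta)\|\big\}
\]
is defined for every $\eta$ and is $\chi$-Lipschitz with respect to $\|\nabla\cdot\|$. On $\G_1$ it differs from $\Psi$ by at most $\chi\delta$. Put $Q(u,y):=\hat\Psi(Z(u,y+\cdot))$. By~\eqref{eq:B1} and~\eqref{eq:B3}, replacing $\Psi(h(u,y+\cdot))$ by $Q(u,y)$ changes the sum by
\[
O(m\chi\delta^{1-5\kappa})=O(\delta^{5\kappa}m^{1/2}),
\]
since $m^{1/2}\le c\delta^{-2}$. It remains to estimate $\sum KVQ$.

Let $Q_\ell(u,y):=\E[Q(u,y)|\F_{(u-\ell)^+}]$. For $j\le u$, the field $Z(u)$ is the sum of $P^jZ(u-j)$ and an independent copy of $Z(j)$. The Lipschitz property and~\eqref{eq:Z} therefore give
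\[
\E[Q(u,y)|\F_{u-j}]=\E Q(j,\cdot)+O\big(\chi(1+j)^{-1/4}\big).
\]
By~\eqref{eq:mu} we have $\E Q(n,\cdot)\les\chi\delta$. Taking $u=n$ and expectations, we see that $\E Q(j,\cdot)\les\chi(1+j)^{-1/4}$ for $j\le n$. Thus
\begin{equation}\label{eq:Q}
Q_\ell(u,y)\les\chi(1+\ell\wedge u)^{-1/4}.
\end{equation}

Let $V_\ell(u,y)$ be the value of $V$ at time $(u-\ell)^+\wedge(\tau-1)$, at whichever of $y$ and $y+\frac12$ lies on the appropriate lattice. It is $\F_{(u-\ell)^+}$-measurable. By~\eqref{eq:B1} and~\eqref{eq:B2},
\[
V_\ell\le2\delta^{-\kappa},\qquad |V_\ell-V_{\ell'}|\le c\delta^{1-4\kappa}\ell'^{1/4}.
\]
With $\ell_*$ the least power of two not below $n$,
\[
V_0Q=\sum_{\ell<\ell_*}\big[V_{\ell'}(Q_\ell-Q_{\ell'})+(V_\ell-V_{\ell'})Q_\ell\big]+V_{\ell_*}Q_{\ell_*},
\]
and both terms in the bracket vanish for $u\le\ell$. The first is centred given $\F_{(u-\ell')^+}$. Dividing the times modulo $\ell'$ and using~\eqref{eq:Q}, we bound its sum against $K$ by
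\[
O\big((\ell'm)^{1/2}\delta^{-\kappa}\chi\ell'^{-1/4}\big)=O(\delta^{9\kappa}m^{1/2}).
\]
The second contributes $O(m\chi\delta^{1-4\kappa})=O(\delta^{6\kappa}m^{1/2})$. The final term contributes $O(\delta^{-\kappa}\chi m^{3/4})=O(\delta^{9\kappa}m^{1/2})$. There are at most $cL$ lags, and the lemma follows.
\end{proof}

The next lemma concerns the linear equation only. Its first part is the usual error estimate for lattice schemes (compare Gy\"ongy~\cite{Gy}), and its second part follows the argument of Mueller~\cite{Mu}. We write $\Y_N(t,x):=\Y(t/N^2,x/N)$.

\begin{lemma}\label{lem:lin}
Let $B(t)$ be $\F_t$-measurable with $\|B(t)\|\le\delta^{4\kappa}$. Define $Y^*(0):=Y(0)$ and
\[
Y^*(t+1):=PY^*(t)+\delta\theta(t+1)\big(PY^*(t)+B(t)\big).
\]
With overwhelming probability, for all $t\le n$,
\[
\|Y^*(t)-\Y_N(t)\|\le\delta^{3\kappa}\qquad\text{and}\qquad 2\delta^\kappa\le\Y_N(t)\le\tfrac12\delta^{-\kappa}.
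\]
\end{lemma}

\begin{proof}
Fix $q\ge2$ and let $a(t):=\max_x\|Y^*(t,x)-\Y_N(t,x)\|_{L^q(\Omega)}^2$. We compare
\[
Y^*(t,x)=P^tY(0,x)+\delta\sum_{s<t}\sum_yp_{t-1-s}(x-y)\theta(s+1,y)(PY^*+B)(s,y)
\]
with the mild form of~\eqref{eq:she}, recalling that $\delta\xi(s+1,y)=NW(\mathcal C(s,y))$. The terms coming from the Lipschitz initial condition differ by at most $c\delta$. The variables $\theta-\beta\xi$ are centred and have $L^q$ norm at most $c\delta$. On $\mathcal C(s,y)$, the field $\Y$ is within $c\delta$ of $P\Y_N(s,y)$ in $L^q$. Finally, if $\mathcal P$ is the heat kernel of $\frac18\partial_x^2$ on $\T$, the local central limit theorem gives
\[
\sum_y\int_{\mathcal C(s,y)}\big|Np_{t-1-s}(x-y)-\mathcal P_{t/N^2-v}(x/N-z)\big|^2\,dv\,dz\le c\delta^2(t-s)^{-3/2}.
\]
The Burkholder--Davis--Gundy and Minkowski inequalities now yield
\[
a(t)\le c\delta^{8\kappa}+c\delta^2\sum_{s<t}(t-s)^{-1/2}a(s).
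\]
As $\delta^2n^{1/2}\le c$, iterating once and applying Gronwall's lemma gives $a(t)\le c\delta^{8\kappa}$. The first claim follows from Markov's inequality, because $q$ is arbitrary.

The upper bound on $\Y_N$ holds because $\sup\Y$ has all moments. For the lower bound let $\tau_j$ be the first time at which $\min\Y=2^{-j}\min\Y(0)$. Let $\pi(v)$ be the probability that the solution of~\eqref{eq:she} started from $1$ takes the value $1/2$ by time $v$. By continuity, $\pi(v)\to0$ as $v\to0$. Linearity, monotonicity and the strong Markov property show that, conditionally on the past, $\tau_{j+1}-\tau_j\le v$ has probability at most $\pi(v)$. If $\tau_{2j}\le T$, then at least $j$ of the gaps are at most $T/j$. Hence $\P(\tau_{2j}\le T)\le(4\pi(T/j))^j$, which decays faster than any exponential in $j$.
\end{proof}

We can now remove the stopping time. In the last step of the proof the gradient of $Y$ is expanded in terms of that of $Z$, a device familiar from the pathwise theory of Hairer~\cite{Ha}.

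\begin{lemma}\label{lem:boot}
With overwhelming probability, $\tau>n$ and $\|Y(t)-\Y_N(t)\|\le2\delta^{3\kappa}$ for all $t\le n$.
\end{lemma}

\begin{proof}
Fix $1\le t\le n$. All estimates below are made on $\{\tau\ge t\}$, where they also hold at earlier times. It suffices to verify \eqref{eq:B1}--\eqref{eq:B3} and the stated bound at time $t$. Put $U(s):=\one_{s<\tau}(PY(s)+\delta^2f(s))$. By~\eqref{eq:CH}, for $u<t$,
\begin{equation}\label{eq:mild}
Y(t)=P^{t-u}Y(u)+I(u,t)+M(u,t),
\end{equation}
where
\[
I(u,t):=\delta^2\sum_{s=u}^{t-1}P^{t-1-s}f(s),\qquad M(u,t):=\delta\sum_{s=u}^{t-1}P^{t-1-s}\big(U(s)\theta(s+1)\big).
\]
Divide the sums into blocks $m\le t-s<2m$ with $m=1,2,4,\dots$ By~\eqref{eq:kernel}, Lemma~\ref{lem:avg} applies on each block to $p_{t-1-s}(x-y)$ and to $m^{1/2}\nabla p_{t-1-s}(x-y)$. It gives
\begin{equation}\label{eq:I}
\|I(u,t)\|\les\delta^{1+5\kappa}(t-u)^{1/4}\les\delta^{5\kappa},\qquad \|\nabla I(0,t)\|\les\delta^{2-\kappa}.
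\end{equation}

\emph{Condition~\eqref{eq:B1}.} The field $Y(s)-I(0,s)$ satisfies the recursion of Lemma~\ref{lem:lin} with $B(s)=I(0,s+1)$, which is $\F_s$-measurable. By~\eqref{eq:I}, truncating $B$ at $\pm\delta^{4\kappa}$ changes nothing before time $t$, with overwhelming probability. Lemma~\ref{lem:lin} then gives $\|Y(t)-\Y_N(t)\|\le2\delta^{3\kappa}$, and also~\eqref{eq:B1}.

\emph{Condition~\eqref{eq:B2}.} For $s<\tau$ both $f(s)$ and $U(s)$ are $O(\delta^{-\kappa})$. By Lemma~\ref{lem:mart}, \eqref{eq:kernel} and~\eqref{eq:var},
\[
\|M(u,t)\|\les\delta^{1-\kappa}(t-u)^{1/4},\qquad M(0,t)(x)-M(0,t)(y)\les\delta^{1-\kappa}|x-y|^{1/2}.
\]
We have $\|\nabla Y(0)\|\le c\delta^2$ and $\delta|x-y|\le|x-y|^{1/2}$. So~\eqref{eq:mild} with $u=0$, together with~\eqref{eq:I}, gives $Y(t,x)-Y(t,y)\les\delta^{1-\kappa}|x-y|^{1/2}$. Using this bound for $Y(u)$ in~\eqref{eq:mild}, we obtain
\[
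Y(t,x)-Y(u,y)\les\delta^{1-\kappa}\big((t-u)^{1/4}+|x-y|^{1/2}\big),
\]
which implies~\eqref{eq:B2}.

\emph{Condition~\eqref{eq:B3}.} Fix $x\in\Lambda_{t+1}$. Let $Y_m$ be the value of $Y$ at time $(t-2m)^+$ and at a site nearest to $x$. On the block indexed by $m$, \eqref{eq:B2} gives
\[
\one_{s<\tau}\big(U(s,y)-Y_m\big)\les\delta^{1-2\kappa}\big(m^{1/4}+|x-y|^{1/2}\big),
\]
and the left-hand side is $\F_s$-measurable. By~\eqref{eq:kernel}, the sum of $|\nabla p_{t-1-s}(x-y)|^2(m^{1/2}+|x-y|)$ over the block is at most $c$. By Lemma~\ref{lem:mart}, the contribution of the block to $\nabla M(0,t)(x)$ is therefore $\delta Y_m\Theta_m+O(\delta^{2-2\kappa})$, where
\[
\Theta_m:=\sum_{m\le t-s<2m}\ \sum_y\nabla p_{t-1-s}(x-y)\theta(s+1,y)\les m^{-1/4}.
\]
By~\eqref{eq:B2} at time $t$, replacing $Y_m$ with $Y(t,x-\frac12)$ costs another $O(\delta^{2-2\kappa})$. Since $\theta-\beta_N\xi$ is centred and $O(\delta)$, we have $\sum_m\Theta_m=\beta_N\nabla Z(t,x)+O(\delta)$. In view of~\eqref{eq:mild} and~\eqref{eq:I},
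\[
\nabla Y(t,x)=bY(t,x-\tfrac12)\nabla Z(t,x)+O(\delta^{2-2\kappa}).
\]
Dividing by $Y(t,x-\frac12)\ge\delta^\kappa$ gives $e^{b\nabla h}=1+b\nabla Z+O(\delta^{2-3\kappa})$ at $(t,x)$. Hence $\|\nabla h(t)-\nabla Z(t)\|\les\delta^{1-3\kappa}$. This is the first half of~\eqref{eq:B3}. The second half follows from~\eqref{eq:Z}, because $\delta^{1-4\kappa}\le(1+R)^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:univ}]
On the event of Lemma~\ref{lem:boot} we have $\|\nabla h(t)\|\le L$ for all $t\le n$. There $h$ coincides with $h^N$ for the first choice of $G$, and with $\tilde h^N$ for the second. Let $c_N$, respectively $\tilde c_N$, be $\gamma/\beta_N$, so that the centred height is $\beta_N^{-1}\log Y$. On the same event, \eqref{eq:B1} and $|\beta_N-\beta|\le c\delta$ give
\[
\big|\beta_N^{-1}\log Y-\beta^{-1}\log\Y_N\big|\le c\delta^{2\kappa}+c\delta L\le cN^{-\kappa}.
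\]
This proves Theorem~\ref{thm:univ}.

For the tamed scheme, \eqref{eq:tame} implies $\|h^N(t)\|\le\|h^N(0)\|+\|Z(t)\|+n$ on all of $\Omega$. The supremum of $|H|$ has all moments, by the proof of Lemma~\ref{lem:lin}. So the maximum in Theorem~\ref{thm:main} has $L^{2q}(\Omega)$ norm at most $cN^c$. By the Cauchy--Schwarz inequality, the complement of the event of Lemma~\ref{lem:boot} contributes less than any power of $N^{-1}$. The finitely many small values of $N$ are absorbed in the constant.
\end{proof}

\section{Examples}\label{sec:ex}

We consider three nonlinearities. For $F(u)=|u|$ the model~\eqref{eq:model} becomes
\[
h(t+1,x)=(1-2\delta)Ph(t,x)+2\delta\max\big\{h(t,x-\tfrac12),h(t,x+\tfrac12)\big\}+\xi(t+1,x).
\]
This is the dynamic programming equation of a random walker who collects the rewards $\xi$ and is allowed to choose the next step with probability $2\delta$. At $\delta=1/2$ it is last passage percolation. Theorem~\ref{thm:univ} shows that as $\delta\to0$ the limit is~\eqref{eq:kpz} with $\beta=2\sqrt{2/\pi}$.

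For $F(u)=\one_{|u|>1}$ the interface receives extra growth only where it is steep. This rule is discontinuous and does not preserve the order between two interfaces. Both theorems apply, with $\beta=e^{-1/8}/\sqrt{2\pi}$.

For $F(u)=u^2$ we have $\beta=8$, and~\eqref{eq:scheme} is an explicit scheme for the KPZ equation which converges in all moments. The strength of the taming matters here. In macroscopic variables the nonlinear drift is $NF$ and the time step is $N^{-2}$. Taming pointwise with the square root of the time step, the power used in~\cite{GSS}, would replace $F$ by $u^2/(1+u^2)$. By Theorem~\ref{thm:univ} the limit would then be a KPZ equation with a different constant, $\beta\in(0,1)$.

Without taming, Theorem~\ref{thm:main} fails for $F(u)=u^2$, through the mechanism found for ordinary stochastic differential equations in~\cite{HJK1}. Let $H_0=0$ and $x_0\in\Lambda_1$. Consider the event that $\xi(1,x_0)\ge N$ while all other $\xi(t,x)$ with $t\le N/2$ are at most $1/(4N)$ in modulus. Its probability is at least $\exp(-cN^2\log N)$.

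Let $h^0$ solve~\eqref{eq:model} with $\xi(1,x_0)$ replaced by zero. As long as $\|\nabla h^0\|\le1$, each new slope is a convex combination of two old ones plus an increment of the noise. Hence $\|\nabla h^0(t)\|\le1$ for $t\le N/2$. Let $a_t$ be the value of $\tilde h^N-h^0$ at the point $x_0+(t-1)/2$, the right edge of the region influenced by $\xi(1,x_0)$. Then
\[
a_{t+1}\ge\tfrac12a_t+\delta(a_t^2-2a_t)\ge\delta a_t^2,\qquad \delta a_1\ge2,
\]
so that $\delta a_t\ge2^{2^{t-1}}$ for $t\le N/2$. The slope of $\tilde h^N$ next to this point is at least $a_t-1$ in modulus. Every positive moment of the error therefore tends to infinity, for any choice of the constants $\tilde c_N$.

\end{document}
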